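\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{thm-restate}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\defeq}{\vcentcolon=}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\Expec}{\mathbb{E}}
\newcommand{\game}{\mathcal{F}}
\newcommand{\ver}{\mathcal{V}}
\newcommand{\words}{\mathcal{W}}
\newcommand{\mOne}{\textsf{Merlin}$_1$}
\newcommand{\mTwo}{\textsf{Merlin}$_2$}
\newcommand{\art}{\textsf{Arthur}}
\newcommand{\poly}{\textnormal{poly}}
\newcommand{\polylog}{\textnormal{polylog}}
\newcommand{\Enc}{\textnormal{Enc}}
\newcommand{\agr}{\textnormal{agr}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\step}[1]{\medskip\noindent\textsc{#1}}

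\title{Approximating Free Games:\\ The Exact Exponent and the Whole Range of Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{free game} is a two-prover game with independent questions.
\citet{aim} showed that the value of a free game of size $N$ can be approximated within $\epsilon$ in time $N^{O(\log N/\epsilon^2)}$.
We study whether this exponent is optimal.
First, we reduce the satisfiability of a circuit with $n$ inputs and AND gates, and any number of XOR gates, to a free game of size $2^{O(\sqrt n)}$ with perfect completeness and arbitrarily small constant soundness.
The reduction uses no PCP theorem.
It gives an $\mathsf{AM}(2)$ protocol for 3SAT with $O(\sqrt n)$ bits of communication, removing the polylogarithmic overhead of earlier protocols.
It also shows that, for constant $\epsilon$, the complexity of free games is exactly $N^{\Theta(\log N)}$ unless binary linear codes of length $n$ can be decoded in time $2^{o(n)}$.
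The Exponential Time Hypothesis, which has now been refuted, is not used.
Second, assuming the Satisfiability Hypothesis, we show that the running time for error $\epsilon$ is $2^{\Lambda^{1\pm o(1)}}$, where $\Lambda=\min\{(\log N/\epsilon)^2,\sqrt N\}$.
Such a bound was known only for $\epsilon\geq 2^{-O(\sqrt{\log N})}$.
\end{abstract}

\section{Introduction}

In a \emph{two-prover game}, a verifier sends one question to each of two provers who cannot communicate, and then scores their answers.
The game is \emph{free} if the two questions are independent.
Equivalently, a free game is a constraint satisfaction problem on a complete bipartite graph, over an alphabet that may be large.
Free games are a standard source of quasi-polynomial lower bounds.
They underlie hardness results for approximate Nash equilibria with high welfare~\citep{bkw,dfs}, for entangled games~\citep{bh}, and for public Bayesian persuasion~\citep{ccg}.

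\citet{aim} approximate the value of a free game of size $N$ within an additive error $\epsilon$ in time $N^{O(\log N/\epsilon^2)}$.
Their algorithm enumerates the answers to a small sample of questions, in the spirit of~\citet{lmm}.
Whether the exponent $\log N/\epsilon^2$ is the right one has been answered only in part, and two gaps remain.

The first gap concerns constant $\epsilon$.
The known reductions from 3SAT go through a PCP theorem and inherit its overhead, so they stop short of $N^{\Omega(\log N)}$.
A shorter PCP would no longer close this gap.
The Exponential Time Hypothesis (ETH) was refuted in October 2026 (see~\citealp{openai,mit}), so a game of size $2^{\Theta(\sqrt n)}$ that encodes a 3SAT formula of size $n$ cannot witness such a bound.
One needs a harder source problem, and the natural candidates have dense instances, on which a PCP is far too expensive.

The second gap concerns small $\epsilon$.
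The quadratic dependence on $1/\epsilon$ is known to be necessary only when $\epsilon\geq 2^{-O(\sqrt{\log N})}$.
This leaves out every polynomially small error.

This paper closes the first gap under a worst-case hypothesis on decoding.
It closes the second, up to a $1-o(1)$ power of the exponent, under the Satisfiability Hypothesis.

\subsection{Context: Lower Bounds for Free Games}

\citet{aim} introduce \emph{birthday repetition}.
A 3SAT formula of size $n$ is turned into a gap instance by the PCP theorem of~\citet{dinur}, and each prover is asked about a block of roughly $\sqrt n$ of its clauses or variables.
The result is an $\mathsf{AM}(2)$ protocol with $\sqrt n\,\polylog(n)$ bits of communication.
Under ETH, it gave a lower bound of $N^{\tilde\Omega(\log N)}$.
\citet{bpr} and~\citet{dfs} replace the random blocks with a fixed partition, and~\citet{mr} show that birthday repetition also reduces the soundness error.
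In all these works the communication is at least the square root of the length of the PCP.
With the recent PCP of length $O(n\log n)$ by~\citet{gj}, that quantity is $\sqrt{n\log n}$.

The exact exponent $\log N$ can be obtained by assuming a gap rather than creating one.
One way is Gap-ETH, which implies ETH and is therefore false.
Another is the average-case hardness of planted clique, along the lines of~\citet{hk}.
We are not aware of an earlier derivation from the worst-case hardness of an exact problem.

For vanishing errors, the lower bound of~\citet{aim} has an exponent that is linear in $1/\epsilon$, and they ask whether it can be made quadratic.
\citet{golowich} answers positively when $\epsilon=o(1)$ and $\epsilon\geq 2^{-a\sqrt{\log N}}$, for a small constant $a>0$.
In that range he rules out time $N^{(\log N/\epsilon^2)^{1-\gamma}}$ for every $\gamma>0$.
After the refutation of ETH, bounds of this form are naturally based on the Satisfiability Hypothesis (SH) of~\citet{sh}, as advocated by the~\citet{mit}.
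However, SH is too coarse to separate $N^{\log N}$ from $N^{o(\log N)}$.

\subsection{Our Results and Techniques}

The \emph{multiplicative size} of a circuit made of XOR and AND gates is the number of its inputs plus the number of its AND gates.
Our main result is an unconditional reduction in which the size of the game depends on this quantity alone.

\begin{restatable}{theorem}{mainTheorem}\label{th:main}
Fix $\delta\in(0,1)$.
Given a circuit of multiplicative size $n$ and length $s$, one can compute in deterministic time $2^{O(\sqrt n)}\poly(s)$ a free game of size $2^{O(\sqrt n)}$ whose value is $1$ if the circuit is satisfiable, and less than $\delta$ otherwise.
The verifier of the game runs in time $\poly(s)$.
\end{restatable}

In particular, 3SAT formulas of size $n$ have an $\mathsf{AM}(2)$ protocol with $O(\sqrt n)$ bits of communication.
The same holds for decoding a linear code of length $n$, even though such an instance takes $\Theta(n^2)$ bits to write down.
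This is what gives the exact exponent.
We call \emph{Exponential Decoding Hypothesis} (EDH) the statement that decoding requires time $2^{\Omega(n)}$ in the worst case (Section~\ref{sec:hyp}).

\begin{restatable}{corollary}{exactCorollary}\label{cor:exact}
Assuming EDH, for every $\delta\in(0,1)$, distinguishing free games of value $1$ from free games of value less than $\delta$ requires time $N^{\Omega(\log N)}$.
Hence, for every constant $\epsilon<1/2$, the complexity of approximating the value within $\epsilon$ is $N^{\Theta(\log N)}$.
\end{restatable}

Our second result covers vanishing errors.
It shows that sampling is essentially optimal down to $\epsilon\approx N^{-1/4}$, and that exhaustive search is essentially optimal from there on.

\begin{restatable}{corollary}{rangeCorollary}\label{cor:range}
There is a constant $\epsilon_0>0$ with the following property.
Let $\epsilon(N)\in(0,\epsilon_0]$ be a rational function value computable in time $\poly(N)$, with $\epsilon(2N)\geq\epsilon(N)/2$, and let
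\[
\Lambda(N)\defeq\min\Big\{\big(\log N/\epsilon(N)\big)^2,\ \sqrt N\Big\}.
\]
The value of a free game of size $N$ can be approximated within $\epsilon(N)$ in time $2^{O(\Lambda(N))}$.
Assuming SH, for every $\gamma>0$, it cannot be approximated within $\epsilon(N)$ in time $2^{\Lambda(N)^{1-\gamma}}\poly(N)$.
\end{restatable}

Both reductions start from a device of~\citet{ccg}.
To prove that public persuasion is hard, they encode each of the roughly $\sqrt n$ answers of one prover with an error-correcting code, and introduce variables for the \emph{columns} of the resulting table.
A column is no longer than a single answer, yet it depends on all the answers, and a change to one answer is visible in a constant fraction of the columns.
They apply this device to a game whose gap has already been created by a PCP.
We move it inside the game, by asking one prover for a column of the encoded witness.
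If the code supports multiplication, the columns create the gap by themselves (Section~\ref{sec:exact}).
If the code is the Hadamard transform over the reals, a rounded column carries a weak signal about many more bits than it contains, and this gives the dependence on $\epsilon$ (Section~\ref{sec:range}).

Several other ingredients are borrowed.
The three checks in Section~\ref{sec:exact} are those of the Ligero proof system~\citep{ligero}, and the linear check goes back to~\citet{aw}.
We observe that a proof system of this shape is a free game, and we keep both its questions and its answers within $O(\sqrt n)$ bits.
Algebraic-geometry codes were used to remove logarithmic factors by~\citet{bkkms}, in their linear-length PCPs with $n^{\gamma}$ queries, and by~\citet{rubinstein}.
Codes applied in parallel to many rows also appear in the work of~\citet{glrsw} on parameterized constraint satisfaction.
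Lemma~\ref{lem:agreement} is a statement of the kind studied by~\citet{rvw} and~\citet{bks}; we include a direct proof of the form we need.
In Section~\ref{sec:range}, the use of unequal block sizes, with a Hadamard-type code on the long side, follows~\citet{golowich}.
We reach polynomially small errors by means of a quadratic score, whose analysis needs only one orthogonal basis and hence very few questions.

Two limitations should be kept in mind.
We do not know whether EDH follows from SH.
Moreover, one prover in Theorem~\ref{th:main} has many more than $\log N$ questions, so Corollary~\ref{cor:exact} does not automatically carry over to applications, such as Nash equilibria, whose reductions need $O(\log N)$ questions.

\section{Preliminaries}

This section defines free games (Section~\ref{sec:games}), the circuits we reduce from (Section~\ref{sec:circuits}), and our hypotheses (Section~\ref{sec:hyp}).
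It then expresses decoding as a circuit problem (Section~\ref{sec:decoding}).\footnote{We write $[m]$ for $\{1,\ldots,m\}$, and logarithms are in base two. The size of a 3SAT formula is its number of variables plus its number of clauses. All algorithms are deterministic. Since our reductions are deterministic, the lower bounds extend to randomized algorithms under the randomized forms of the hypotheses.}

\subsection{Free Games}\label{sec:games}

A free game $\game$ is played by two provers, \mOne{} and \mTwo, and a verifier, \art.
It consists of question sets $\mathcal X,\mathcal Y$, answer sets $\Xi_1,\Xi_2$, and a table $\ver:\mathcal X\times\mathcal Y\times\Xi_1\times\Xi_2\to[0,1]$.
Its \emph{size} is $N\defeq|\mathcal X||\mathcal Y||\Xi_1||\Xi_2|$, and the entries of $\ver$ are rationals with $O(\log N)$ bits.
Its \emph{value} is
\[
\omega(\game)\defeq\max_{a:\mathcal X\to\Xi_1,\ b:\mathcal Y\to\Xi_2}\ \Expec_{x,y}\big[\ver(x,y,a(x),b(y))\big],
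\]
where $x$ and $y$ are uniform and independent.
An $\mathsf{AM}(2)$ protocol is a family of free games with a polynomial-time verifier and a constant gap in value between yes- and no-instances.
Its communication is $\log N$.

\begin{theorem}[\citealp{aim}]\label{th:upper}
The value of a free game of size $N$ can be approximated within $\epsilon$ in time $N^{O(\log N/\epsilon^2)}$.
\end{theorem}

\subsection{Circuits with Free XOR Gates}\label{sec:circuits}

Our circuits have Boolean inputs, the constant $1$, and two-input XOR and AND gates.
The \emph{length} of a circuit is the length of its description.
A 3SAT formula of size $n$ is a circuit of multiplicative size $O(n)$.
We use the following standard normal form.

\begin{lemma}\label{lem:normal}
Let $q$ be a fixed power of two.
Given a circuit of multiplicative size $n$, one can compute in polynomial time $2n+1$ affine equations over $\Fq$ in unknowns $u,v,w\in\Fq^n$ with the following property.
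The circuit is satisfiable if and only if the equations have a solution such that $u_iv_i=w_i$ for every $i\in[n]$.
\end{lemma}
\begin{proof}
Number the inputs and the AND gates in topological order, and let $w_i$ stand for the value of the $i$-th one.
Every wire is an affine function of the $w_i$ with coefficients in $\Ftwo$.
If $i$ is an input, write $u_i=w_i$ and $v_i=w_i$.
If $i$ is an AND gate, equate $u_i$ and $v_i$ with the affine functions on its two incoming wires.
Finally, equate the output with $1$.
A satisfying input gives a solution.
Conversely, in any solution each input satisfies $w_i^2=w_i$ and hence lies in $\Ftwo$.
By induction, every $w_i$ is then the true value of its gate.
\end{proof}

\subsection{Hardness Hypotheses}\label{sec:hyp}

In the \textsc{Decoding} problem we are given a matrix $M\in\Ftwo^{m\times n}$ with $m\leq n$, a vector $y\in\Ftwo^m$, and an integer $h$.
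We must decide whether $Mx=y$ has a solution of Hamming weight at most $h$.

\begin{definition}[EDH]
There is a constant $\kappa>0$ such that \textsc{Decoding} cannot be solved in time $O(2^{\kappa n})$.
\end{definition}

\textsc{Decoding} is NP-complete~\citep{bmt}.
The algorithms developed for it since~\citet{prange} take time $2^{\Theta(n)}$ even on random codes of constant rate (see, e.g.,~\citealp{bjmm}), and code-based cryptography relies on this difficulty.
EDH asks only for worst-case hardness.
The subexponential algorithms for 3SAT do not refute it by the obvious route, because multiplying by a general matrix $M$ takes $n^{2-o(1)}$ gates.

\begin{definition}[SH]
For every $\gamma>0$, 3SAT formulas of size $n$ cannot be decided in time $2^{O(n^{1-\gamma})}$.
\end{definition}

This form is equivalent to the original hypothesis of~\citet{sh}, as shown by the~\citet{mit}.

\subsection{An Application: Decoding Linear Codes}\label{sec:decoding}

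\begin{example}\label{ex:decoding}
Take an instance $(M,y,h)$ of \textsc{Decoding}, and consider the following circuit with input $x\in\Ftwo^n$.
It computes $Mx+y$ using XOR gates only, and it checks that the result is zero with fewer than $n$ AND gates.
It computes the weight of $x$ with a binary tree of adders, which takes $\sum_j\lceil n/2^j\rceil\cdot O(j)=O(n)$ gates.
It compares the weight with $h$ using $O(\log n)$ further gates.
This circuit has multiplicative size $O(n)$, and it is satisfiable exactly when $(M,y,h)$ is a yes-instance.
\end{example}

\section{Technical Toolkit}

We collect the facts we need about codes (Section~\ref{sec:codes}) and about formulas with a gap (Section~\ref{sec:gap}).
The latter are used only in Section~\ref{sec:range}.

\subsection{Multiplication Codes}\label{sec:codes}

For a subset $S$ of a finite set $P$, we call $\mu(S)\defeq|S|/|P|$ the \emph{density} of $S$.
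Products of vectors in $\Fq^P$ are taken coordinate by coordinate.

\begin{theorem}[\citealp{gs,shum}]\label{th:tower}
Fix a power of two $r\geq4$, and let $q=r^2$.
For every $m\geq1$, there is a function field over $\Fq$ of genus $g\leq r^m$ with a rational place $P_\infty$ and at least $r^m(r-1)$ other rational places.
For every $a\geq 0$, the evaluations at these places of a basis of the Riemann--Roch space $L(aP_\infty)$ can be computed in time $\poly(r^m,a)$.
\end{theorem}

\begin{lemma}\label{lem:code}
For every constant $\eta\in(0,1)$ there is a power of two $q\geq16/\eta$ such that the following holds.
Given $k$, one can construct in time $\poly(k)$ sets $K\subseteq P$, linear codes $C\subseteq C'\subseteq\Fq^P$, and a linear map $\Enc:\Fq^K\to C$ such that:
\begin{enumerate}
\item $|K|=k$, and $|P|=O(k)$ is a power of two;
\item the restriction of $\Enc(z)$ to $K$ is $z$;
\item the product of two elements of $C$ belongs to $C'$;
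\item every nonzero element of $C'$ vanishes on a set of density at most $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a power of two $r\geq16/\eta$, and the least $m\geq1$ with $r^{m+1}/2\geq4k/\eta$.
Let $P$ consist of $r^{m+1}/2$ of the rational places other than $P_\infty$ given by Theorem~\ref{th:tower}, and let $K$ be any $k$ of them.
Set $a\defeq2g+k-1$.
Let $C$ and $C'$ be the evaluations on $P$ of $L(aP_\infty)$ and $L(2aP_\infty)$, respectively.
Item 3 is immediate.

By the Riemann--Roch theorem, $L(aP_\infty)$ has dimension $g+k$, and its subspace of functions vanishing on $K$ has dimension $g$.
Restriction to $K$ is therefore onto, and we let $\Enc$ be a linear right inverse.
Finally, a nonzero function in $L(2aP_\infty)$ has at most $2a\leq4g+2k\leq8|P|/r+\eta|P|/2\leq\eta|P|$ zeros.
\end{proof}

We also use a weak form of the Johnson bound.

\begin{lemma}\label{lem:johnson}
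A family of subsets of $P$, each of density at least $\beta>0$, with pairwise intersections of density at most $\beta^2/2$, has fewer than $2/\beta$ members.
\end{lemma}
\begin{proof}
Otherwise, take $m=\lceil2/\beta\rceil$ members.
By inclusion--exclusion, their union has density at least $m\beta\,(1-(m-1)\beta/4)$.
Since $m\beta\geq2$ and $(m-1)\beta<2$, this is greater than $1$.
\end{proof}

\subsection{Gap Formulas and Their Partitions}\label{sec:gap}

\begin{theorem}[\citealp{dinur}]\label{th:dinur}
There are a constant $\rho\in(0,1)$, a power of two $d\geq2$, and a function $\nu_0(n)=n\,\polylog(n)$ with the following property.
Given a 3SAT formula $\varphi$ of size $n$ and an integer $\nu\geq\nu_0(n)$, one can compute in time $\poly(n,\nu)$ a CNF formula $\varphi'$ with exactly $\nu$ variables such that:
\begin{enumerate}
\item each clause has between $1$ and $3$ variables, and each variable occurs in between $1$ and $d$ clauses;
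\item if $\varphi$ is satisfiable, then so is $\varphi'$;
\item if $\varphi$ is unsatisfiable, then every assignment violates at least $\rho\nu$ clauses of $\varphi'$.
\end{enumerate}
\end{theorem}

The usual statement does not prescribe $\nu$.
To obtain this form, take as many disjoint copies of Dinur's formula as fit, and give each remaining variable a unit clause.
This changes $\rho$ by a constant factor.

The next lemma is a variant of the partition lemmas of~\citet{bpr} and~\citet{golowich}.

\begin{lemma}\label{lem:partition}
Let the variables of $\varphi'$ be split into $\ell$ blocks of size $\nu/\ell$.
In polynomial time, one can split the clauses into $4d\nu/\ell$ classes, some possibly empty, so that each class has at most one clause meeting any given block.
In particular, each class has at most $\ell$ clauses.
\end{lemma}
\begin{proof}
A block meets at most $d\nu/\ell$ clauses, and a clause meets at most three blocks.
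Each clause therefore shares a block with fewer than $3d\nu/\ell$ other clauses, and greedy coloring gives the classes.
\end{proof}

\section{Correlated Agreement}

A dishonest prover may report columns that do not come from any encoded table.
The lemma of this section deals with that possibility.
It says that if a random element of a linear space of words has noticeable agreement with a code, then all the elements agree with the code on one common set.

A \emph{word} is a function $F:P\to\Fq^3$.
For a linear space $D$ of words, whose elements we call \emph{codewords}, let
\[
\agr(F,D)\defeq\max_{h\in D}\ \mu(\{t\in P:F(t)=h(t)\}).
\]

\begin{lemma}\label{lem:agreement}
Let $\alpha\in(0,1)$, $\eta\defeq\alpha^4/8$, and $q\geq16/\eta$.
Let $D$ and $\words$ be $\Fq$-linear spaces of words, and suppose that every nonzero element of $D$ vanishes on a set of density at most $\eta$.
If $\Expec_{F\in\words}[\agr(F,D)]\geq2\alpha$, then there is a set $S\subseteq P$ with $\mu(S)\geq\alpha/2$ such that every $F\in\words$ coincides on $S$ with some codeword.
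\end{lemma}
\begin{proof}
For each $F\in\words$, fix a codeword $h_F$ attaining $\agr(F,D)$, and let $A_F$ be the set on which the two agree.
Call $F$ \emph{heavy} if $\mu(A_F)\geq\alpha$.
At least an $\alpha$ fraction of $\words$ is heavy.
For a heavy $F$, say that $G\in\words$ is \emph{tame on $F$} if some codeword agrees with $G$ on at least $9/10$ of $A_F$.

\step{Step 1: a fixed word is tame on most heavy words.}
We show that, for every $G\in\words$,
\begin{equation}\label{eq:tame}
\Pr_{F\in\words}[F\text{ is heavy and }G\text{ is not tame on }F]\leq\frac{42}{\alpha^3q}.
\end{equation}
This is clear for $G=0$.
Otherwise, $\words$ is partitioned into lines $\{F+zG:z\in\Fq\}$, and it suffices to show that each line contains at most $42/\alpha^3$ words of the kind counted in~\eqref{eq:tame}.
Fix a line.
Write $h_z$ and $A_z$ for the codeword and the set attached to $F+zG$, and let $Z$ be the set of $z$ for which $F+zG$ is heavy.

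For $(u,v)\in D^2$, let $Q_{u,v}$ be the set on which $F=u$ and $G=v$.
Let $\mathcal L$ consist of the pairs with $\mu(Q_{u,v})\geq\alpha^2/2$.
The sets of two distinct pairs intersect in density at most $\eta=(\alpha^2/2)^2/2$.
Hence $|\mathcal L|\leq4/\alpha^2$ by Lemma~\ref{lem:johnson}.

Call $z\in Z$ \emph{isolated} if $\mu(A_z\cap A_{z'})\leq\alpha^2/2$ for all other $z'\in Z$.
By Lemma~\ref{lem:johnson}, at most $2/\alpha$ elements are isolated.
If $z\in Z$ is not isolated, choose a $z'$ witnessing this, and solve $h_z=u+zv$, $h_{z'}=u+z'v$ for $(u,v)\in D^2$.
Then $A_z\cap A_{z'}\subseteq Q_{u,v}$, so $(u,v)\in\mathcal L$.

Now fix $(u,v)\in\mathcal L$, and consider all $z\in Z$ with $h_z=u+zv$.
A point lying in two of the corresponding sets $A_z$ lies in $Q_{u,v}$.
Thus the sets $A_z\setminus Q_{u,v}$ are pairwise disjoint, and at most $10/\alpha$ of them have density greater than $\alpha/10$.
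For each of the other values of $z$, the codeword $v$ agrees with $G$ on at least $9/10$ of $A_z$, so $G$ is tame on $F+zG$.
In total, at most $2/\alpha+(4/\alpha^2)(10/\alpha)\leq42/\alpha^3$ values of $z$ are exceptional.
This proves~\eqref{eq:tame}.

\step{Step 2: unique decoding on one set.}
Since $q\geq128/\alpha^4$, the right-hand side of~\eqref{eq:tame} is less than $\alpha/2$.
Averaging over $G$, we find a heavy $F$ on which more than half of $\words$ is tame.
Let $A\defeq A_F$, and measure weights as fractions of $A$.

The tame words form more than half of the group $\words$, so every $G\in\words$ is a sum of two of them.
Therefore the restriction of $G$ to $A$ is the restriction of a codeword plus an error $e_G$ of weight at most $1/5$.
A nonzero codeword has weight at least $1-\eta/\alpha>3/5$ on $A$, so $e_G$ is unique.
The words $e_G+e_{G'}-e_{G+G'}$ and $ze_G-e_{zG}$ are restrictions of codewords and have weight at most $3/5$, so they are zero.
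Hence the map $G\mapsto e_G$ is linear.

Let $E\subseteq A$ be the union of the supports of the errors.
By linearity, each $t\in E$ has $e_G(t)\neq0$ for at least half of the words $G$.
Since every error has weight at most $1/5$, we get $|E|\leq2|A|/5$.
The set $S\defeq A\setminus E$ has density at least $3\alpha/5$, and all the errors vanish on it.
\end{proof}

\section{The Exact Exponent at Constant Error}\label{sec:exact}

We now prove the main result.

\mainTheorem*

\begin{proof}
\textsc{Overview.}
We write the witness as a table with $O(\sqrt n)$ rows and columns, and we encode each row.
\mTwo{} is asked for one column of the encoded table.
\mOne{} is asked for three codewords, which are random combinations of the rows, of the product constraints, and of the affine equations.
One coordinate of each of these codewords can be recomputed from one column, and \art{} checks that coordinate.
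\mOne{} does not need to know which column is chosen, and \mTwo{} does not need to know which combinations are chosen.
The two questions can therefore be independent.

\step{Construction.}
Let $\alpha\defeq\delta/3$, $\eta\defeq\alpha^4/8$, and $k\defeq\lceil\sqrt n\,\rceil$.
Take $q,K,P,C,C'$, and $\Enc$ from Lemma~\ref{lem:code}.
Apply Lemma~\ref{lem:normal} over $\Fq$, and extend $u,v,w$ to length $k^2$ with new unknowns that occur in no affine equation.
Arrange the unknowns in rows $Z_1,\ldots,Z_{3k}\in\Fq^K$, with $u$ in the first $k$ rows, $v$ in the next $k$, and $w$ in the last $k$.
The product constraints become
\begin{equation}\label{eq:products}
Z_iZ_{k+i}=Z_{2k+i}\qquad\text{for each }i\in[k].
\end{equation}

There are too many affine equations for \art{} to send a fully random combination of them, so we first encode them.
Apply Lemma~\ref{lem:code} again, with the same $\eta$ and message length $2n+1$.
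Call its encoder $\Enc'$ and its set of coordinates $J$, so that $|J|=O(n)$.
For a table $Z$, let $\mathrm{res}(Z)\in\Fq^{2n+1}$ list, for each affine equation, the difference between its two sides.
For $j\in J$, \emph{equation $j$} is the condition $\Enc'(\mathrm{res}(Z))(j)=0$.
This condition is affine in $Z$, so we can write it as
\begin{equation}\label{eq:combined}
\sum_{i=1}^{3k}\ \sum_{t\in K}c_{j,i}(t)\,Z_i(t)=\beta_j,\qquad\text{with }c_{j,i}\in\Fq^K\text{ and }\beta_j\in\Fq.
\end{equation}
A table that satisfies all the original equations satisfies equation $j$ for every $j$.
Any other table satisfies it for at most an $\eta$ fraction of $J$.
Let $\hat c_{j,i}\defeq\Enc(c_{j,i})$.
Let $e\in C$ be the encoding of a unit vector, so that $\sum_{t\in K}e(t)=1$.

Define three linear codes:
\[
D_1\defeq C,\qquad
D_2\defeq\{f\in C':f\text{ vanishes on }K\},\qquad
D_3\defeq\Big\{f\in C':\sum_{t\in K}f(t)=0\Big\}.
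\]
We view $D\defeq D_1\times D_2\times D_3$ as a space of words $P\to\Fq^3$.
Every nonzero element of $D$ vanishes on a set of density at most $\eta$.
The game is as follows.
\begin{enumerate}
\item \mOne{} receives a uniform $j\in J$ and a uniform $\lambda=(\lambda',\lambda'',\lambda''')\in\Fq^{3k}\times\Fq^k\times\Fq$.
He answers with a codeword $h\in D$.
\item \mTwo{} receives a uniform $t\in P$.
He answers with a vector $\zeta\in\Fq^{3k}$.
\item \art{} pays $1$ if $h(t)=\Phi_{j,\lambda}(t,\zeta)$, and $0$ otherwise, where
\[
\Phi_{j,\lambda}(t,\zeta)\defeq\Bigg(
\sum_{i=1}^{3k}\lambda'_i\zeta_i,\quad
\sum_{i=1}^{k}\lambda''_i\big(\zeta_i\zeta_{k+i}-\zeta_{2k+i}\big),\quad
\lambda'''\Big(\sum_{i=1}^{3k}\hat c_{j,i}(t)\,\zeta_i-\beta_j\,e(t)\Big)
\Bigg).
\]
\end{enumerate}
The size of the game is at most $|J|\,q^{4k+1}\cdot|P|\cdot q^{3|P|}\cdot q^{3k}$.
Since $q$ is a constant and $|P|=O(k)$, this is $2^{O(\sqrt n)}$.
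Each entry of the table can be computed in time $\poly(s)$.

\step{Completeness.}
Let $Z$ satisfy~\eqref{eq:products} and all the affine equations, and let $f_i\defeq\Enc(Z_i)$.
\mTwo{} answers $t$ with the column $f(t)\defeq(f_1(t),\ldots,f_{3k}(t))$.
\mOne{} answers $(j,\lambda)$ with the word $t\mapsto\Phi_{j,\lambda}(t,f(t))$.
We check that this word belongs to $D$.
Its first component is a combination of the $f_i$, so it lies in $C$.
Its second component lies in $C'$, and it vanishes on $K$ by~\eqref{eq:products}.
Its third component lies in $C'$, and it sums to zero over $K$ by~\eqref{eq:combined}.
Thus the answer is legal, and \art{} always pays $1$.

\step{Soundness.}
Let the circuit be unsatisfiable, and suppose that some pair of strategies has payoff at least $\delta=3\alpha$.
Let $f=(f_1,\ldots,f_{3k}):P\to\Fq^{3k}$ be the strategy of \mTwo.
Call $j\in J$ \emph{good} if the payoff conditioned on $j$ is at least $2\alpha$.
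At least an $\alpha$ fraction of $J$ is good.

Fix a good $j$.
The word $t\mapsto\Phi_{j,\lambda}(t,f(t))$ depends linearly on $\lambda$.
As $\lambda$ varies, it is therefore uniformly distributed over a linear space $\words_j$.
Since \mOne{} must answer with a codeword, we have $\Expec_{F\in\words_j}[\agr(F,D)]\geq2\alpha$.
Lemma~\ref{lem:agreement} gives a set $S$ of density at least $\alpha/2>\eta$ on which every word of $\words_j$ coincides with a codeword.
Letting $\lambda$ range over the unit vectors, we obtain the following on $S$:
\begin{enumerate}
\item[(i)] each $f_i$ coincides with some $g_i\in C$;
\item[(ii)] each $f_if_{k+i}-f_{2k+i}$, for $i\in[k]$, coincides with an element of $D_2$;
\item[(iii)] $\sum_i\hat c_{j,i}f_i-\beta_je$ coincides with an element of $D_3$.
\end{enumerate}
By (i), we may replace each $f_i$ with $g_i$ in (ii) and (iii).
The resulting functions belong to $C'$, and two elements of $C'$ that coincide on $S$ are equal.
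Therefore
\[
g_ig_{k+i}-g_{2k+i}\in D_2\quad\text{for each }i\in[k],
\qquad\text{and}\qquad
\sum_i\hat c_{j,i}g_i-\beta_je\in D_3.
\]
In other words, the restriction of $g=(g_1,\ldots,g_{3k})$ to $K$ is a table that satisfies~\eqref{eq:products} and equation $j$.

The tuple $g$ may depend on $j$, but there are few possibilities for it.
Each such tuple belongs to $C^{3k}$ and agrees with $f$ on a set of density at least $\alpha/2$.
Two distinct tuples agree with each other on a set of density at most $\eta\leq(\alpha/2)^2/2$.
By Lemma~\ref{lem:johnson}, fewer than $4/\alpha$ tuples arise.

Each of the corresponding tables satisfies~\eqref{eq:products}.
As the circuit is unsatisfiable, each must violate one of the original affine equations, and so it satisfies equation $j$ for at most an $\eta$ fraction of $J$.
The fraction of good indices is therefore at most $4\eta/\alpha=\alpha^3/2<\alpha$, a contradiction.
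\end{proof}

\exactCorollary*

\begin{proof}
By Example~\ref{ex:decoding} and Theorem~\ref{th:main}, an instance of \textsc{Decoding} of length $n$ reduces, in time $2^{O(\sqrt n)}$, to a game of size $N\leq2^{c\sqrt n}$, where $c$ depends only on $\delta$.
An algorithm running in time $O(N^{\kappa'\log N})$ would solve \textsc{Decoding} in time $O(2^{\kappa'c^2n})+2^{O(\sqrt n)}$.
For $\kappa'=\kappa/c^2$, this contradicts EDH.

For the second statement, choose $\delta<1-2\epsilon$.
An approximation within $\epsilon$ then separates the two cases, and Theorem~\ref{th:upper} gives the matching upper bound.
\end{proof}

The communication in Theorem~\ref{th:main} is optimal under the same hypothesis.
Indeed, by Theorem~\ref{th:upper}, an $\mathsf{AM}(2)$ protocol for \textsc{Decoding} with $o(\sqrt n)$ bits would give an algorithm running in time $2^{o(n)}$.

\section{The Whole Range of Errors}\label{sec:range}

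For small errors, we need games that encode about $(\log N/\epsilon)^2$ variables.
The next theorem provides them, with $\ell$ in the role of $\log N$ and $B$ in the role of $1/\epsilon^2$.
The size of the games is only quadratic in $B$, which is what allows $\epsilon$ to go down to $N^{-1/4}$.

\begin{theorem}\label{th:small}
There are constants $c\in(0,1)$ and $c'\geq1$ with the following property.
Let $\varphi$ be a 3SAT formula of size $n$.
Let $\ell\geq1$ be a power of two and $B\geq4$ a power of four, with $B\ell^2\geq\nu_0(n)$.
In time $\poly(n,B,2^\ell)$ one can compute a number $\theta$ and $B^4$ free games, whose sizes are powers of two not exceeding $B^22^{c'\ell}$, such that:
\begin{enumerate}
\item if $\varphi$ is satisfiable, some game has value at least $\theta+c/\sqrt B$;
\item if $\varphi$ is unsatisfiable, every game has value at most $\theta$.
\end{enumerate}
\end{theorem}

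\begin{proof}
\textsc{Overview.}
\mOne{} assigns a few clauses at a time.
Averaging his claims gives each variable a value in $[-1,1]$, and these values can all be $\pm1$ only if the formula is satisfiable.
We arrange the variables in rows of length $B$, apply a Hadamard transform to each row, and ask \mTwo{} for one column of a block of rows.
He is paid by a quadratic score.
By Parseval's identity, the best score is governed by the mean square of the averaged claims.

\step{Construction.}
Apply Theorem~\ref{th:dinur} with $\nu\defeq B\ell^2$.
We write truth values as $\pm1$, and we let $d_v\in[d]$ be the number of clauses containing the variable $v$.
Split the variables into $\ell$ blocks, and each block into $\ell$ rows of length $B$.
Let $i(v)$ be the row containing $v$, and let $p(v)\in[B]$ be the position of $v$ in it.
Split the clauses into $4d\nu/\ell$ classes by Lemma~\ref{lem:partition}.

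Let $\lambda\defeq\rho/d^2$, and let $R$ be a constant power of two with $R^2\geq8/\lambda$.
Let $\Gamma$ be the set of the $2R^2$ multiples of $1/R$ in $(-R,R]$.
Let $H\in\{\pm1\}^{B\times B}$ be the Sylvester--Hadamard matrix, so that $H^\top H=B\cdot I$.
Let $\Sigma$ be a $4$-wise independent family of $B^4$ vectors in $\{\pm1\}^B$; for instance, take one bit of each value of a polynomial of degree at most $3$ over the field with $B$ elements.
For each $\sigma\in\Sigma$, we define a game $\game_\sigma$.
\begin{enumerate}
\item \mOne{} receives a class $x$.
He answers with an element of $[8]^\ell$, which names a satisfying assignment for each clause in the class.
(Labels are repeated or ignored as necessary, so that every answer is legal.)
\item \mTwo{} receives a block $y$ and a column index $\tau\in[B]$.
He answers with a number $b_i\in\Gamma$ for each row $i$ of the block.
\item At most one clause of class $x$ meets block $y$.
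Let $I$ be the set of variables of that clause lying in the block, with $I=\emptyset$ if there is no such clause.
For $v\in I$, let $a_v\in\{\pm1\}$ be the value that \mOne{} gives to $v$ in that clause.
\art{} pays $1/2+U/(8R^2)$, where
\[
U\defeq\sum_{v\in I}\frac{H_{\tau,p(v)}\,\sigma_{p(v)}\,a_v\,b_{i(v)}}{d_v}
\ -\ \frac{1}{8d\sqrt B}\cdot\frac1\ell\sum_{i\text{ in block }y}b_i^2 .
\]
\end{enumerate}
Since $|U|\leq3R+R^2\leq4R^2$, the payoff lies in $[0,1]$.
The size of the game is $4dB\ell\cdot B\ell\cdot8^\ell\cdot(2R^2)^\ell$.
This is a power of two, and it is at most $B^22^{c'\ell}$ for a suitable constant $c'$.

We now compute the payoff of an arbitrary pair of strategies.
Let $\bar a_v\in[-1,1]$ be the average, over the $d_v$ clauses containing $v$, of the value that \mOne{} gives to $v$.
Let $b_{\tau,i}$ be the number that \mTwo{} reports for row $i$ and column $\tau$.
Define the encoded table
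\[
w_{\tau,i}\defeq\frac1{\sqrt B}\sum_{v\text{ in row }i}H_{\tau,p(v)}\,\sigma_{p(v)}\,\bar a_v .
\]
There are $B\cdot\ell^2=\nu$ pairs $(\tau,i)$, and $(4d\nu/\ell)\cdot\ell\cdot B=4d\nu B$ triples $(x,y,\tau)$.
For each $\tau$, every occurrence of a variable in a clause contributes to exactly one pair $(x,y)$.
Hence the first term of $U$ has expectation
\[
\frac1{4d\nu B}\sum_{\tau,i}\sqrt B\,w_{\tau,i}\,b_{\tau,i}=\frac1{8d\sqrt B}\avg_{\tau,i}\ 2w_{\tau,i}b_{\tau,i}.
\]
The subtracted term has expectation $\frac1{8d\sqrt B}\avg_{\tau,i}b_{\tau,i}^2$.
Because $H/\sqrt B$ is orthogonal, $\avg_{\tau,i}w_{\tau,i}^2=\avg_v\bar a_v^2$.
Using $2wb-b^2=w^2-(w-b)^2$, we conclude that
\begin{equation}\label{eq:score}
8d\sqrt B\cdot\Expec[U]=\avg_v\ \bar a_v^2-\avg_{\tau,i}\ (w_{\tau,i}-b_{\tau,i})^2 .
\end{equation}
We set
\[
\theta\defeq\frac12+\frac{1-\lambda}{64dR^2\sqrt B},\qquad c\defeq\frac{\lambda}{128dR^2}.
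\]

\step{Completeness.}
Let \mOne{} follow a satisfying assignment of $\varphi'$, so that $\bar a_v=\pm1$ for every $v$.
For a uniform $\sigma\in\Sigma$, $4$-wise independence gives $\Expec_\sigma[w_{\tau,i}^4]=(3B^2-2B)/B^2\leq3$.
Hence some $\sigma$ has $\avg_{\tau,i}w_{\tau,i}^4\leq3$.

In the game $\game_\sigma$, let \mTwo{} report the element of $\Gamma$ closest to $w_{\tau,i}$ if $|w_{\tau,i}|\leq R$, and $0$ otherwise.
The squared error is at most $1/R^2$ in the first case, and at most $w_{\tau,i}^4/R^2$ in the second.
The average squared error is therefore at most $4/R^2\leq\lambda/2$.
The right-hand side of~\eqref{eq:score} is then at least $1-\lambda/2$, which gives $\omega(\game_\sigma)\geq\theta+c/\sqrt B$.

\step{Soundness.}
Fix any $\sigma$ and any strategies.
Let $z_v\in\{\pm1\}$ be the sign of $\bar a_v$, with ties broken arbitrarily.
The assignment $z$ violates at least $\rho\nu$ clauses.
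\mOne{} satisfies each of these clauses, so in each of them he gives some variable a value different from $z_v$.
At least $\rho\nu/d$ distinct variables are affected.
For each of them,
\[
\bar a_v^2\leq|\bar a_v|=z_v\bar a_v\leq1-2/d_v\leq1-2/d .
\]
Thus $\avg_v\bar a_v^2\leq1-2\rho/d^2\leq1-\lambda$.
By~\eqref{eq:score}, we get $\omega(\game_\sigma)\leq\theta$.
\end{proof}

It remains to choose $\ell$ and $B$ for a prescribed error.

\rangeCorollary*

\begin{proof}
For the upper bound, Theorem~\ref{th:upper} gives time $2^{O((\log N/\epsilon)^2)}$.
Alternatively, one of the provers, say \mOne, has $|\mathcal X||\Xi_1|\leq\sqrt N$, and hence at most $2^{\sqrt N}$ strategies.
Trying each of them against a best response gives the exact value in time $2^{O(\sqrt N)}$.

For the lower bound, take $c$ and $c'$ from Theorem~\ref{th:small}, and let $\epsilon_0\defeq c/6$.
For a sufficiently large power of two $N$, write $\epsilon=\epsilon(N)$ and $\Lambda=\Lambda(N)$, and choose the parameters as follows.
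\begin{itemize}
\item Suppose $\epsilon\geq N^{-1/8}$.
Let $\ell$ be the largest power of two not exceeding $\log N/(2c')$, and let $B$ be the largest power of four not exceeding $(c/3\epsilon)^2$.
Then $B^2\leq\sqrt N$, $2^{c'\ell}\leq\sqrt N$, and $B\ell^2=\Omega(\Lambda)$.
\item Suppose $\epsilon<N^{-1/8}$.
Let $\ell=1$, and let $B$ be the largest power of four not exceeding $\min\{(c/3\epsilon)^2,\,2^{-c'/2}\sqrt N\}$.
Then $B=\Omega(\Lambda/\log^2N)$.
Moreover $\Lambda\geq N^{1/4}$, so $B=\Omega(\Lambda/\log^2\Lambda)$.
\end{itemize}
In both cases, for an absolute constant $c_1>0$,
\[
B\geq4,\qquad B^22^{c'\ell}\leq N,\qquad c/\sqrt B\geq3\epsilon,\qquad B\ell^2\geq c_1\Lambda/\log^2\Lambda .
\]

Given a formula of size $n$, let $N$ be the least sufficiently large power of two such that $c_1\Lambda/\log^2\Lambda\geq\nu_0(n)$.
It exists because $\Lambda\geq\log^2N$ for large $N$.
The condition on $\epsilon(2N)$ gives $\Lambda(N)\leq16\,\Lambda(N/2)$, so by minimality $\Lambda\leq n\,\polylog(n)$.

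Build the games of Theorem~\ref{th:small}, and duplicate answers so that each game has size exactly $N$.
This does not change their values.
Approximations of these values within $\epsilon$ decide the formula: it is satisfiable if and only if some estimate exceeds $\theta+\epsilon$.

There are $B^4\leq N^2$ games, and $\log N\leq\sqrt\Lambda$.
Suppose that each game could be handled in time $2^{\Lambda^{1-\gamma}}\poly(N)$, where we may assume $\gamma\leq1/2$.
Then 3SAT would be decided in time $2^{O(\Lambda^{1-\gamma})}\leq2^{O(n^{1-\gamma/2})}$, contradicting SH.
\end{proof}

\end{document}
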